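\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
{\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\Rhyp}{\mathcal{R}_{\mathrm{hyp}}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\Tr}{\operatorname{Tr}}
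\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cartan}{\operatorname{Cartan}}

\begin{document}

\begin{center}
{\LARGE\bf A class of nonamenable McDuff factors whose \vspace{0.5ex}\\
Cartan subalgebras are all conjugate}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We extend the Connes--Feldman--Weiss uniqueness theorem to a class of nonamenable McDuff factors. Let $M$ be the crossed product of a free strongly ergodic probability measure preserving action of a nonelementary hyperbolic group and let $R$ be the hyperfinite II$_1$ factor. We prove that any two Cartan subalgebras of $M \ovt R$ are conjugate by an automorphism. This yields nonamenable stable equivalence relations that are determined by their von Neumann algebra. We also show that strong ergodicity cannot be omitted: the conclusion fails for a mixing action of the free group $\F_2$.
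\end{abstract}

\section{Introduction}

By a theorem of Feldman and Moore \cite{FM77}, choosing a Cartan subalgebra in a II$_1$ factor $N$ amounts to writing $N$ as the von Neumann algebra $\rL_\Omega \cS$ of a II$_1$ equivalence relation $\cS$, twisted by a $2$-cocycle $\Omega$. The factor $N$ determines $\cS$ and the class of $\Omega$ exactly when all its Cartan subalgebras are conjugate by automorphisms of $N$.

This is known to happen for two very different reasons. The first is amenability. Connes, Feldman and Weiss \cite{CFW81} proved that $\Aut R$ acts transitively on the Cartan subalgebras of the hyperfinite II$_1$ factor $R$. Outer automorphisms are essential here, since $R$ has uncountably many unitary conjugacy classes of Cartan subalgebras \cite{Pa85}. The second reason is rigidity, and it gives uniqueness up to unitary conjugacy. After the first examples of Ozawa and Popa \cite{OP10}, Popa and Vaes \cite{PV14a,PV14b} obtained this for $\rL^\infty(X) \rtimes \Gamma$ whenever $\Gamma \actson X$ is a free ergodic probability measure preserving (p.m.p.) action of a nonabelian free group or a nonelementary hyperbolic group. A recent preprint of Zhao \cite{Zh26} does the same for the Bernoulli actions of all nonamenable groups.

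Neither reason applies to a nonamenable McDuff factor $N \cong N \ovt R$. If such a factor has a Cartan subalgebra, it has so many that their unitary conjugacy classes cannot be classified by countable structures \cite{Sp18}. The only uniqueness that can hold is the one of \cite{CFW81}, and the first counterexample to that, due to Connes and Jones \cite{CJ82}, is in fact a McDuff factor. This leads to the following problem. \emph{Is $R$ the only McDuff factor that has exactly one Cartan subalgebra up to conjugacy by an automorphism?} Equivalently, can a nonamenable equivalence relation that is stable in the sense of Jones and Schmidt \cite{JS87} be recovered from its II$_1$ factor, among all twisted equivalence relations? To our knowledge, no such example was known.

The obvious candidates are the factors $M \ovt R$, where $M = \rL^\infty(X) \rtimes \Gamma$ is one of the crossed products of Popa and Vaes. In many cases $M \ovt R$ has an essentially unique decomposition as the tensor product of a non-McDuff factor and $R$, by \cite[Theorem 5.1]{Po07} and \cite{IS19}. These results do not locate the Cartan subalgebras, which need not be compatible with any tensor product decomposition. The closest earlier work is that of Spaas \cite{Sp18}. He showed that, up to unitary conjugacy, every Cartan subalgebra of $M \ovt R$ is the direct integral of a field $(B_x)_{x \in X}$ of Cartan subalgebras of $R$ whose unitary conjugacy class is constant on $\Gamma$-orbits. He constructed many such fields when the action is not strongly ergodic. His examples with many Cartan subalgebras up to automorphism use a nonamenable factor from \cite{SV12} in the place of $R$.

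In this paper we solve the above problem. We prove that over a strongly ergodic action all these fields are trivial, so that $M \ovt R$ has a unique Cartan subalgebra up to conjugacy by an automorphism. One could suspect that strong ergodicity is superfluous, since any two fibers $B_x$ and $B_y$ are conjugate by an automorphism of $R$ anyway. In the last section we show that it is not. So uniqueness of the Cartan subalgebra up to automorphism is in general not preserved under tensoring with $R$.

\subsection*{Terminology}

All von Neumann algebras have separable predual, and $R$ always denotes the hyperfinite II$_1$ factor. A \emph{Cartan subalgebra} of a II$_1$ factor $(N,\tau)$ is a maximal abelian subalgebra $B$ such that the unitaries normalizing $B$ generate $N$. We write $E_B$ for the trace preserving conditional expectation onto $B$. The set $\cartan(N)$ of all Cartan subalgebras carries the $\sigma$-algebra generated by the maps $B \mapsto \tau(E_B(a)b)$, $a,b \in N$. It is a standard Borel space by \cite{SV12}. We write $B \sim C$ if $C = uBu^*$ for some unitary $u \in N$.

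We denote by $\Rhyp$ the hyperfinite II$_1$ equivalence relation, realized as eventual equality on $\{0,1\}^\N$. A II$_1$ equivalence relation $\cS$ is \emph{stable} if $\cS \cong \cS \times \Rhyp$.

A p.m.p.\ action $\Gamma \actson (X,\mu)$ of a countable group is \emph{strongly ergodic} if $\mu(U_n)(1-\mu(U_n)) \to 0$ for every sequence of measurable sets with $\mu(g U_n \sd U_n) \to 0$ for all $g \in \Gamma$. Following \cite{Ef75}, we call $\Gamma$ \emph{inner amenable} if its conjugation representation on $\ell^2(\Gamma \setminus \{e\})$ has almost invariant unit vectors.

A nonamenable group $\Gamma$ is \emph{relatively strongly solid} if, in every tracial crossed product $P \rtimes \Gamma$, a subalgebra that is amenable relative to $P$ either intertwines into $P$ or has a normalizer that is amenable relative to $P$. Nonabelian free groups and nonelementary hyperbolic groups have this property \cite{PV14a,PV14b}. We only use it through Theorem \ref{thm.spaas}.

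\subsection*{Statement of the main results}

\begin{theorem}\label{thm.main}
Let $\Gamma$ be a nonelementary hyperbolic group, or any other relatively strongly solid group. Let $\Gamma \actson (X,\mu)$ be a free strongly ergodic p.m.p.\ action and put $M = \rL^\infty(X) \rtimes \Gamma$.
\begin{enumerate}
\item Every Cartan subalgebra of $M \ovt R$ is unitarily conjugate to $\rL^\infty(X) \ovt B$ for some Cartan subalgebra $B \subset R$, and $B$ is unique up to unitary conjugacy.
\item Any two Cartan subalgebras of $M \ovt R$ are conjugate by an automorphism. It can be taken of the form $\Ad u \circ (\id \ot \alpha)$ with $\alpha \in \Aut R$.
\item If $M \ovt R \cong \rL_\Omega \cS$ for a II$_1$ equivalence relation $\cS$ and a $2$-cocycle $\Omega$, then $\cS \cong \cR(\Gamma \actson X) \times \Rhyp$ and $\Omega$ is a coboundary.
\end{enumerate}
\end{theorem}

\begin{example}
Theorem \ref{thm.main} covers the Bernoulli actions of nonelementary hyperbolic groups. If the hyperbolic group has property (T), it covers all its free ergodic p.m.p.\ actions. It also covers $\SL(2,\Z) \actson \T^2$. So if $S_\infty$ denotes the group of finitary permutations of $\N$, the group factor of $(\Z^2 \rtimes \SL(2,\Z)) \times S_\infty$ has a unique Cartan subalgebra up to conjugacy by an automorphism.
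\end{example}

The main step in the proof concerns the hyperfinite factor, and holds for arbitrary groups.

\begin{theorem}\label{thm.fields}
Let $\Gamma \actson (X,\mu)$ be a strongly ergodic p.m.p.\ action of a countable group. Let $X \to \cartan(R) : x \mapsto B_x$ be a measurable map such that $B_{g \cdot x} \sim B_x$ for all $g \in \Gamma$ and a.e.\ $x \in X$. Then there exists $B \in \cartan(R)$ such that $B_x \sim B$ for a.e.\ $x \in X$.
\end{theorem}

With a hyperfinite equivalence relation in the place of $\sim$, this statement is due to Jones and Schmidt \cite{JS87}. Theorem \ref{thm.fields} does not reduce to that case, because $\sim$ is not classifiable by countable structures \cite{Sp18}.

Our last result applies in particular to all nonabelian free groups.

\begin{theorem}\label{thm.counter}
Let $\Gamma$ be a countable group that is not inner amenable and that has $\F_2$ as a quotient. Put $\Lambda = \bigoplus_\N \Z/2\Z$. There exist free ergodic p.m.p.\ actions $\Gamma \actson X$ and $\Gamma \times \Lambda \actson Z$ such that
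$$\rL^\infty(Z) \rtimes (\Gamma \times \Lambda) \cong (\rL^\infty(X) \rtimes \Gamma) \ovt R \; ,$$
while $\cR(\Gamma \times \Lambda \actson Z)$ is not isomorphic to $\cR(\Gamma \actson X) \times \Rhyp$. Hence $(\rL^\infty(X) \rtimes \Gamma) \ovt R$ has two Cartan subalgebras that are not conjugate by an automorphism. For $\Gamma = \F_2$, the action $\Gamma \actson X$ can be chosen mixing.
\end{theorem}

\section{Proof of the main Theorem \ref{thm.main}}

We first attach to every Cartan subalgebra of $R$ a state on a UHF algebra, in such a way that unitary conjugacy can be read off from the tails of these states.

Write $R = \overline{\bigotimes}_{n \geq 1} M_2(\mathbb{C})$. For $0 \leq k < l$, let $N_{k,l} \subset R$ be the tensor product of the factors in the positions $k+1,\ldots,l$, and let $R_k$ be the weak closure of $\bigcup_l N_{k,l}$. Define the UHF algebra $\cA_k$ as the inductive limit, for $l \to \infty$, of the matrix algebras $N_{k,l} \ot N_{k,l}\op$. Every Hilbert $R$-bimodule carries a representation of $\cA_k$, given by $(a \ot b\op) \xi = a \xi b$.

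For $B \in \cartan(R)$, consider the basic construction $\langle R,e_B \rangle$ with its trace $\Tr(a e_B b) = \tau(ab)$, and the $R$-bimodule $\cH_B = \rL^2(\langle R,e_B \rangle,\Tr)$. The unit vector $e_B \in \cH_B$ generates this bimodule and commutes with $B$. It satisfies $\|a e_B\| = \|e_B a\| = \|a\|_2$ for all $a \in R$. Its vector state on $\cA_0$ is
$$\vphi_B(a \ot b\op) = \langle a e_B b, e_B \rangle = \tau(E_B(a) b) \; .$$
In particular, $B \mapsto \vphi_B(T)$ is measurable for every $T \in \cA_0$. For $B,C \in \cartan(R)$ we put
$$d_k(B,C) = \bigl\| (\vphi_B - \vphi_C)|_{\cA_k} \bigr\| \in [0,2] \; .$$
Since $\cA_k$ is separable, $d_k$ is a measurable function of $(B,C)$. It decreases with $k$.

We use Popa's conjugacy criterion \cite[Theorem A.1]{Po06} in the following form: if $B,C \in \cartan(R)$ and $\cH_C$ contains a nonzero vector that commutes with $B$, then $B \sim C$. The next lemma combines it with the argument behind Powers' criterion for quasi-equivalence of states on a UHF algebra \cite{Pow67}.

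\begin{lemma}\label{lem.tail}
For $B,C \in \cartan(R)$, the following statements are equivalent.
\begin{enumerate}
\item[(a)] $B \sim C$.
\item[(b)] $d_k(B,C) \to 0$ as $k \to \infty$.
\item[(c)] $d_k(B,C) < 2$ for some $k \geq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) $\Rightarrow$ (b). Write $C = uBu^*$. Since $E_C(a) = u E_B(u^* a u) u^*$, the state $\vphi_C$ is the vector state of $u e_B u^* \in \cH_B$. Choose unitaries $u_k \in N_{0,k}$ with $\|u - u_k\|_2 \to 0$. As $u_k$ commutes with $R_k$, the vectors $u_k e_B u_k^*$ and $e_B$ define the same state on $\cA_k$. Therefore
$$d_k(B,C) \leq 2 \, \| u e_B u^* - u_k e_B u_k^* \| \leq 4 \, \|u - u_k\|_2 \to 0 \; .$$

(b) $\Rightarrow$ (c) is trivial.

(c) $\Rightarrow$ (a). Suppose that the representations of $\cA_k$ on $\cH_B$ and $\cH_C$ have no nonzero intertwiner. Then $1 \oplus (-1)$ belongs to the bicommutant of $\cA_k$ acting on $\cH_B \oplus \cH_C$, and Kaplansky's density theorem gives $d_k(B,C) = 2$. So by (c) there is a nonzero bounded intertwiner $T : \cH_B \to \cH_C$. The left and right actions of $R$ are normal, so that $T$ is $R_k$-bimodular.

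The matrix algebra $N_{0,k} \ot N_{0,k}\op$ acts on $\cH_B$ and $\cH_C$ by $R_k$-bimodular operators. Let $(f_{ij})$ be a system of matrix units for it. Take $i,j$ with $f_{ii} T f_{jj} \neq 0$ and put $T' = \sum_m f_{mi} T f_{jm}$. Then $T'$ is $R_k$-bimodular and commutes with all the matrix units. Since $R = N_{0,k} \ot R_k$, this means that $T'$ is $R$-bimodular. It is nonzero because $f_{i1} T' f_{1j} = f_{ii} T f_{jj}$. As $e_B$ generates $\cH_B$, the vector $T'(e_B) \in \cH_C$ is nonzero. It commutes with $B$, and Popa's criterion gives $B \sim C$.
\end{proof}

We can now deduce Theorem \ref{thm.fields} from a general fact about almost invariant families of states, which we prove as Theorem \ref{thm.states} in the next section.

\begin{proof}[Proof of Theorem \ref{thm.fields}]
Let $S \subset \Gamma$ and $\delta > 0$ be given by Theorem \ref{thm.states} for $\eps = 1$. They only depend on the action. By Lemma \ref{lem.tail}, we have $d_k(B_{g \cdot x},B_x) \to 0$ for all $g \in \Gamma$ and a.e.\ $x \in X$. By dominated convergence, we can fix $k \geq 1$ such that
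$$\int_X d_k(B_{g \cdot x},B_x) \, d\mu(x) \leq \delta \quad\text{for all}\;\; g \in S \; .$$
Theorem \ref{thm.states}, applied to the restrictions of the states $\vphi_{B_x}$ to $\cA_k$, gives
$$\iint_{X \times X} d_k(B_x,B_y) \, d\mu(x) \, d\mu(y) \leq 1 \; .$$
So there is a $y \in X$ such that $\{x \mid d_k(B_x,B_y) < 2\}$ has positive measure. By Lemma \ref{lem.tail}, the set $\{x \mid B_x \sim B_y\}$ is measurable and has positive measure. It is essentially $\Gamma$-invariant, and hence conull.
\end{proof}

To pass from fields to arbitrary Cartan subalgebras, we use the following result of Spaas, which builds on \cite{PV14a,PV14b}. It is \cite[Theorem A]{Sp18} together with the paragraph that follows it.

\begin{theorem}[Spaas]\label{thm.spaas}
Let $\Gamma$ be relatively strongly solid, let $\Gamma \actson (X,\mu)$ be a free ergodic p.m.p.\ action and let $N$ be a II$_1$ factor. Every Cartan subalgebra of $(\rL^\infty(X) \rtimes \Gamma) \ovt N$ is unitarily conjugate to one of the form
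$$\int_X^\oplus B_x \, d\mu(x) \subset \rL^\infty(X) \ovt N \; ,$$
where $(B_x)_{x \in X}$ is a measurable field of Cartan subalgebras of $N$ with $B_{g \cdot x} \sim B_x$ for all $g \in \Gamma$ and a.e.\ $x \in X$. Every such field defines a Cartan subalgebra. Two such fields $(B_x)$ and $(C_x)$ define unitarily conjugate Cartan subalgebras iff $B_x \sim C_x$ for a.e.\ $x \in X$.
\end{theorem}

\subsubsection*{Proof of Theorem \ref{thm.main}}

\begin{proof}
{\bf Proof of 1.} Let $\cB \subset M \ovt R$ be a Cartan subalgebra. After a unitary conjugacy, $\cB$ is the direct integral of a field $(B_x)$ as in Theorem \ref{thm.spaas}. For $a \in R$, the function $x \mapsto E_{B_x}(a)$ represents the element $E_\cB(1 \ot a)$ of $\rL^\infty(X) \ovt R$. So $x \mapsto B_x$ is a measurable map to $\cartan(R)$. Theorem \ref{thm.fields} provides $B \in \cartan(R)$ with $B_x \sim B$ a.e. The last statement of Theorem \ref{thm.spaas} shows that $\cB \sim \rL^\infty(X) \ovt B$, and also that $B$ is unique up to unitary conjugacy.

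{\bf Proof of 2.} By 1, the two Cartan subalgebras are unitarily conjugate to $\rL^\infty(X) \ovt B_1$ and $\rL^\infty(X) \ovt B_2$. By \cite{CFW81}, there is an $\alpha \in \Aut R$ with $\alpha(B_1) = B_2$. Since the inner automorphisms form a normal subgroup, the statement follows.

{\bf Proof of 3.} The isomorphism $\rL_\Omega \cS \cong M \ovt R$ provides a Cartan subalgebra of $M \ovt R$. By 2, an automorphism carries it onto $\rL^\infty(X) \ovt D$, where $D \subset R$ is the diagonal subalgebra. The latter has equivalence relation $\cR(\Gamma \actson X) \times \Rhyp$ and trivial $2$-cocycle. By \cite{FM77}, the equivalence relation and the class of the $2$-cocycle are invariants of the Cartan inclusion.
\end{proof}

\begin{remark}\label{rem.necessary}
The conclusion of Theorem \ref{thm.fields} fails for every ergodic action that is not strongly ergodic, as in \cite{Sp18}. Indeed, choose sets $U_n \subset X$ whose measures stay away from $0$ and $1$ and such that $\sum_n \mu(g U_n \sd U_n) < \infty$ for all $g \in \Gamma$. Let $s_0,s_1 \in M_2(\mathbb{C})$ be anticommuting self-adjoint unitaries. Let $B_x$ be generated by a copy of $s_1$ in each position $n$ with $x \in U_n$, and a copy of $s_0$ in every other position. Evaluating on $s_0 \ot s_0\op$ in one position and using Lemma \ref{lem.tail}, we see that $B_x \sim B_y$ iff $1_{U_n}(x) = 1_{U_n}(y)$ for all large $n$. By the Borel--Cantelli lemma, $B_{g \cdot x} \sim B_x$ a.e. If almost all $B_x$ were unitarily conjugate, we would get $\mu(U_n)(1-\mu(U_n)) \to 0$.

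These fields say nothing about statement 2 of Theorem \ref{thm.main}. Showing that this statement can fail takes the construction of Section \ref{sec.counter}.
\end{remark}

\begin{remark}
The Bernoulli action of $\F_2$ is strongly ergodic and its orbits are null sets. By Theorem \ref{thm.fields}, its orbit equivalence relation is not Borel reducible to $\sim$ on $\cartan(R)$. The same then holds for the isomorphism relation of countable graphs. There is no reduction in the other direction by \cite{Sp18}. So graph isomorphism and unitary conjugacy of Cartan subalgebras of $R$ are incomparable.
\end{remark}

\section{An ergodic theorem for families of states}

We call a family $(\vphi_x)_{x \in X}$ of states on a separable C$^*$-algebra $\cA$ measurable if $x \mapsto \vphi_x(T)$ is measurable for every $T \in \cA$. The point of the following theorem is that $S$ and $\delta$ do not depend on $\cA$, and that the family need not be separable in norm. The proof uses random half-spaces, as in \cite{CW80} and \cite{GW95}.

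\begin{theorem}\label{thm.states}
Let $\Gamma \actson (X,\mu)$ be a strongly ergodic p.m.p.\ action and let $\eps > 0$. There exist a finite set $S \subset \Gamma$ and $\delta > 0$ with the following property. If $\cA$ is a UHF algebra and $(\vphi_x)_{x \in X}$ is a measurable family of states on $\cA$ with
$$\int_X \|\vphi_{g \cdot x} - \vphi_x\| \, d\mu(x) \leq \delta \quad\text{for all}\;\; g \in S \; ,$$
then $\displaystyle\iint_{X \times X} \|\vphi_x - \vphi_y\| \, d\mu(x) \, d\mu(y) \leq \eps$.
\end{theorem}

\begin{proof}
Put $\eta = \eps/(8\pi)$. By strong ergodicity, there are a finite set $S \subset \Gamma$ and $\kappa > 0$ such that $\mu(U)(1-\mu(U)) \leq \eta$ whenever $\sum_{g \in S} \mu(g^{-1} U \sd U) < \kappa$. It follows that every measurable set $U \subset X$ satisfies
\begin{equation}\label{eq.strong}
\mu(U)(1-\mu(U)) \leq \eta + \frac{1}{\kappa} \sum_{g \in S} \mu(g^{-1} U \sd U) \; .
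\end{equation}
Choose $\delta > 0$ such that $2\pi \kappa^{-1} |S| \sqrt{\delta} \leq \eps/2$.

Assume first that $\cA$ is a matrix algebra. Let $\xi_x$ be the positive square root of the density matrix of $\vphi_x$. It is a unit vector in the real Hilbert space $V$ of self-adjoint matrices with the Hilbert--Schmidt norm. By the Powers--St{\o}rmer inequality \cite{PS70} and the Cauchy--Schwarz inequality,
$$\|\xi_x - \xi_y\|^2 \leq \|\vphi_x - \vphi_y\| \leq 2 \, \|\xi_x - \xi_y\| \; .$$
Let $\theta(x,y) \in [0,\pi]$ be the angle between $\xi_x$ and $\xi_y$. It lies between $\|\xi_x - \xi_y\|$ and $\frac{\pi}{2} \|\xi_x - \xi_y\|$. Hence
\begin{equation}\label{eq.angle}
\frac{1}{2} \, \|\vphi_x - \vphi_y\| \leq \theta(x,y) \leq \frac{\pi}{2} \, \|\vphi_x - \vphi_y\|^{1/2} \; .
\end{equation}
Let $\gamma$ be a standard Gaussian random vector in $V$ and put $U_\gamma = \{x \in X \mid \langle \xi_x,\gamma \rangle > 0\}$. By rotation invariance, the probability that $U_\gamma$ contains exactly one of $x$ and $y$ equals $\theta(x,y)/\pi$. Applying \eqref{eq.strong} to $U_\gamma$ and taking expectations, we get
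$$\frac{1}{2\pi} \iint_{X \times X} \theta(x,y) \, d\mu(x) \, d\mu(y) \leq \eta + \frac{1}{\kappa \pi} \sum_{g \in S} \int_X \theta(g \cdot x,x) \, d\mu(x) \; .$$
By \eqref{eq.angle} and Jensen's inequality, each integral on the right is at most $\frac{\pi}{2} \sqrt{\delta}$. Using \eqref{eq.angle} on the left as well, we conclude that
$$\iint_{X \times X} \|\vphi_x - \vphi_y\| \, d\mu(x) \, d\mu(y) \leq 4\pi\eta + \frac{2\pi |S|}{\kappa} \sqrt{\delta} \leq \eps \; .$$

In general, $\cA$ is the closure of an increasing union of unital matrix subalgebras $\cA^{(l)}$. The restrictions of the $\vphi_x$ to $\cA^{(l)}$ satisfy the hypothesis, and hence the conclusion. The norm of $(\vphi_x - \vphi_y)|_{\cA^{(l)}}$ increases to $\|\vphi_x - \vphi_y\|$, so that the theorem follows by monotone convergence.
\end{proof}

\section{Strong ergodicity cannot be omitted; proof of Theorem \ref{thm.counter}}\label{sec.counter}

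We construct a p.m.p.\ action $\Gamma \times K \actson Z$, where $K$ is a compact abelian group containing $\Lambda$ as a dense subgroup. The two Cartan subalgebras will be $\rL^\infty(Z)$ and $\rL^\infty(Z/K) \ovt \rL \Lambda$. Cartan subalgebras of the second kind were studied by Speelman and Vaes \cite{SV12}, in whose examples they carry a nontrivial $2$-cocycle. Here we need the $2$-cocycle to be trivial, although the extension $Z \to Z/K$ is far from trivial. To achieve this, we divide a noisy hypercube by the Hadamard code, which is the construction of Khot and Vishnoi \cite{KV15} for unique games. In this analogy, Theorem \ref{thm.main} corresponds to the fact that unique games on expanders are easy \cite{AKK08}.

Fix a surjective homomorphism $q : \Gamma \to \F_2$, and elements $a,b \in \Gamma$ that map to the free generators. We identify $\F_2$ with the subgroup of $\Gamma$ generated by $a$ and $b$, so that $q$ is a retraction. We write $|\cdot|$ for the word length on $\F_2$ and $\sigma$ for all Koopman representations.

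For $0 < t < 1/2$, let $W_t$ be the space $\{\pm 1\}^{\F_2}$ with the following probability measure. The variable $\omega(e)$ is uniform, the edge variables $\omega(g)\omega(gs)$, for $g \in \F_2$ and $s \in \{a,b\}$, equal $-1$ with probability $t$, and all these variables are independent. The measure is invariant under the left shift and under the sign change $\omega \mapsto -\omega$, and these two actions commute. Let $\pi_t$ be the representation of $\F_2$ on the odd functions in $\rL^2(W_t)$.

\begin{lemma}\label{lem.gap}
The action $\F_2 \actson W_t$ is mixing. If $d \in \N$ satisfies $3(1-2t)^{2d} < 1$ and $\rho$ is any unitary representation of $\F_2$, then $\pi = \pi_t^{\ot d} \ot \rho$ satisfies
$$\|\pi(a)\xi - \xi\|^2 + \|\pi(b)\xi - \xi\|^2 \geq \frac{1}{2} \, \|\xi\|^2 \quad\text{for all vectors}\;\; \xi \; .$$
\end{lemma}

\begin{proof}
An edge variable can be sampled by replacing the value $1$, with probability $2t$, by a uniform sign. Suppose that $F$ and $G$ only depend on the restriction of $\omega$ to the ball of radius $r$ around $e$, and that $|g| > 2r$. The balls of radius $r$ around $e$ and $g$ are joined by a path of $|g|-2r$ edges. Given that a replacement took place on this path, the restrictions of $\omega$ to the two balls are independent and have their original distributions. Hence
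$$\Bigl| \langle \sigma_g(F),G \rangle - \int F \, \int \overline{G} \Bigr| \leq 2 \, \|F\|_\infty \, \|G\|_\infty \, (1-2t)^{|g|-2r} \; .$$
This proves mixing. Odd functions have mean zero, and the sphere of radius $m \geq 1$ in $\F_2$ has $4 \cdot 3^{m-1}$ elements. So $\pi_t^{\ot d}$ has a total set of vectors whose coefficients are square summable, and it is contained in a multiple of the regular representation. By Fell's absorption principle, the same holds for $\pi$. Kesten's theorem \cite{Ke59} then gives $\|\pi(a) + \pi(a)^* + \pi(b) + \pi(b)^*\| \leq 2\sqrt{3}$. The lemma follows because $4 - 2\sqrt{3} > 1/2$.
\end{proof}

For every $n \geq 1$, put $t_n = 2^{-n-1}$. Choose $r_n \in \N$, and a finite direct sum $\Lambda_n$ of copies of $\Z/2\Z$, such that
\begin{equation}\label{eq.choice}
3(1-2t_n)^{2r_n} < 1 \quad\text{and}\quad |\Lambda_n| \geq 4n \cdot 9^{r_n} \; .
\end{equation}
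We view the elements of the dual group $\widehat{\Lambda}_n$ as homomorphisms $\Lambda_n \to \{\pm 1\}$. Define
$$Z_0 = [0,1]^\Gamma \;\; , \quad Z_n = (W_{t_n})^{\widehat{\Lambda}_n} \quad\text{and}\quad Z = \prod_{n \geq 0} Z_n \; ,$$
and denote by $\mu$ the product measure on $Z$. The group $\Gamma$ acts diagonally on $Z$, by the Bernoulli shift on $Z_0$ and through $q$ on each copy of $W_{t_n}$. The finite group $H_n = \{\pm 1\}^{\widehat{\Lambda}_n}$ acts freely on $Z$ by changing the signs of the coordinates of $Z_n$. This action commutes with $\Gamma$. We embed $\Lambda_n$ in $H_n$ by $\lambda \mapsto (\chi(\lambda))_{\chi \in \widehat{\Lambda}_n}$. In this way, $K = \prod_{n \geq 1} \Lambda_n$ acts freely on $Z$. We put
$$\Lambda = \bigoplus_{n \geq 1} \Lambda_n \quad\text{and}\quad X = Z/K \; .$$

By Lemma \ref{lem.gap}, the action $\Gamma \actson Z$ is the product of a mixing action and an ergodic action. So it is ergodic, and it is mixing if $\Gamma = \F_2$. Its quotient $\Gamma \actson X$ has the same properties, and is free because it factors onto $Z_0$. It follows that $\Gamma \times \Lambda \actson Z$ is free and ergodic. We write
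$$N = \rL^\infty(Z) \rtimes (\Gamma \times \Lambda) \; ,$$
with canonical unitaries $u_g$ and $u_\lambda$, and we identify $A = \rL^\infty(X)$ with the algebra of $K$-invariant functions on $Z$.

\begin{lemma}\label{lem.iso}
We have $N \cong (\rL^\infty(X) \rtimes \Gamma) \ovt R$.
\end{lemma}

\begin{proof}
Fix $n \geq 1$. For $\chi \in \widehat{\Lambda}_n$, define
$$f_\chi(z) = z_{n,\chi}(e) \in \{\pm 1\} \quad\text{and}\quad p_\chi = \frac{1}{|\Lambda_n|} \sum_{\lambda \in \Lambda_n} \chi(\lambda) \, u_\lambda \; ,$$
where $z_{n,\chi} \in W_{t_n}$ is the corresponding coordinate of $z \in Z$. The $p_\chi$ are the minimal projections of $\rL \Lambda_n$. Since $u_\lambda f_\chi u_\lambda^* = \chi(\lambda) f_\chi$, we have $f_\chi p_\psi f_\chi = p_{\chi\psi}$. Hence the elements
$$e_{\chi,\psi} = f_\chi \, p_1 \, f_\psi \; , \quad \chi,\psi \in \widehat{\Lambda}_n \; ,$$
form a system of matrix units with $e_{\chi,\chi} = p_\chi$. Denote their linear span by $P_n$. The matrix algebras $P_n$, $n \geq 1$, commute with each other and with $A$. So they generate a copy $P \subset A' \cap N$ of the hyperfinite II$_1$ factor, which contains $\rL \Lambda$.

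We have $f_\chi p_\psi = (f_\chi f_\psi f_{\chi\psi}) \, e_{\chi\psi,\psi}$ and $f_\chi f_\psi f_{\chi\psi} \in A$. Summing over $\psi$, we get $f_\chi \in A \vee P$. Every character of $K$ is the eigenvalue of a finite product of functions $f_\chi$. So these functions, together with $A$, generate $\rL^\infty(Z)$. We conclude that
\begin{equation}\label{eq.generate}
A \vee P = \rL^\infty(Z) \rtimes \Lambda \; .
\end{equation}

For $g \in \Gamma$, define
$$c_\chi(g) = \sigma_g(f_\chi) f_\chi \in A \quad\text{and}\quad w_n(g) = \sum_{\chi \in \widehat{\Lambda}_n} c_\chi(g) \, p_\chi \; .$$
The $w_n(g)$ are self-adjoint unitaries in the abelian algebra $A \vee \rL \Lambda$. The function $c_\chi(g)$ is a product of $|q(g)|$ edge variables, so it equals $-1$ with probability at most $|q(g)| \, t_n$. Therefore $\|w_n(g) - 1\|_1 \leq 2 \, |q(g)| \, t_n$, and the product $w(g) = \prod_n w_n(g)$ converges strongly to a self-adjoint unitary. Put $v_g = w(g) u_g$.

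Since $c_\chi(gh) = c_\chi(g) \, \sigma_g(c_\chi(h))$ and $u_g$ commutes with $\rL \Lambda$, we have $v_{gh} = v_g v_h$. Also, $v_g F v_g^* = \sigma_g(F)$ for all $F \in A$, and $\tau(F v_g) = 0$ if $g \neq e$. So $A$ and the $v_g$ generate a copy $M$ of $\rL^\infty(X) \rtimes \Gamma$. For $\chi,\psi \in \widehat{\Lambda}_n$, we have
$$u_g \, e_{\chi,\psi} \, u_g^* = c_\chi(g) \, c_\psi(g) \, e_{\chi,\psi} = w(g) \, e_{\chi,\psi} \, w(g) \; ,$$
where we used that $w_m(g)$ commutes with $P_n$ for $m \neq n$. Hence $v_g$ commutes with $P$. So $M$ and $P$ are commuting subfactors of $N$, and they generate $N$ by \eqref{eq.generate}. This gives $N \cong M \ovt P$.
\end{proof}

The next lemma says that no set which is thin along the $\Lambda_n$-orbits is almost invariant. We use Bonami's inequality \cite{Bo70} in the following form. Let $F$ be the indicator function of a subset of density $\alpha$ in a cube $\{\pm 1\}^I$, with its uniform probability measure. Then the part $F^{\leq r}$ of degree at most $r$ in its Fourier--Walsh expansion satisfies
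\begin{equation}\label{eq.bonami}
\|F^{\leq r}\|_2^2 \leq 3^r \, \|F\|_{4/3}^2 = 3^r \alpha^{3/2} \; .
\end{equation}

\begin{lemma}\label{lem.thin}
If a measurable set $U \subset Z$ meets every $\Lambda_n$-orbit in at most $n$ points, then
$$\mu(a^{-1} U \sd U) + \mu(b^{-1} U \sd U) \geq \frac{1}{4} \, \mu(U) \; .$$
\end{lemma}

\begin{proof}
For $J \subset \widehat{\Lambda}_n$, let $L_J \subset \rL^2(Z)$ be the subspace of functions that are odd in the variables $z_{n,\chi}$ with $\chi \in J$, and even in the variables $z_{n,\chi}$ with $\chi \notin J$. These are the spectral subspaces for the action of $H_n$. They are $\Gamma$-invariant and their orthogonal direct sum is $\rL^2(Z)$. Let $\Pi$ be the projection onto the sum of the $L_J$ with $|J| \leq r_n$.

For $z \in Z$, consider the function $F_z(h) = 1_U(h \cdot z)$ on the cube $H_n$. It is the indicator function of a set whose density $\alpha(z)$ is at most $n/|\Lambda_n|$, because that set meets every coset of $\Lambda_n$ in at most $n$ points. By \eqref{eq.choice}, we have $3^{r_n} \alpha(z)^{1/2} \leq 1/2$. Since $(\Pi 1_U)(h \cdot z) = F_z^{\leq r_n}(h)$, it follows from \eqref{eq.bonami} that
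$$\|\Pi 1_U\|_2^2 = \int_Z \|F_z^{\leq r_n}\|_2^2 \, d\mu(z) \leq \frac{1}{2} \int_Z \alpha(z) \, d\mu(z) = \frac{1}{2} \, \mu(U) \; .$$
If $|J| > r_n$, the representation of $\F_2$ on $L_J$ is of the form $\pi_{t_n}^{\ot r_n} \ot \rho$. By \eqref{eq.choice} and Lemma \ref{lem.gap},
$$\sum_{s \in \{a,b\}} \|\sigma_s(1_U) - 1_U\|_2^2 \geq \frac{1}{2} \, \|(1-\Pi) 1_U\|_2^2 \geq \frac{1}{4} \, \mu(U) \; . \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.counter}]
In view of Lemma \ref{lem.iso}, it remains to prove that $\cR(\Gamma \times \Lambda \actson Z)$ and $\cR(\Gamma \actson X) \times \Rhyp$ are not isomorphic. Assume that
$$\Delta = (\Delta_1,\Delta_2) : Z \to X \times \{0,1\}^\N$$
is an isomorphism between them. We discard an invariant null set so that $\Delta$ is injective and preserves the equivalence relations everywhere.

We first claim that
\begin{equation}\label{eq.central}
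\eta_n := \max_{\lambda \in \Lambda_n} \; \mu\bigl(\{z \mid \Delta_1(\lambda \cdot z) \neq \Delta_1(z)\}\bigr) \to 0 \quad\text{as}\;\; n \to \infty \; .
\end{equation}
The map $\Delta$ induces an identification $N = Q \rtimes \Gamma$, where $Q \cong \rL^\infty(X) \ovt R$ is the von Neumann algebra of the subequivalence relation given by $\Delta_1(z) = \Delta_1(z')$. So for all $\lambda \in \Lambda$,
$$\|u_\lambda - E_Q(u_\lambda)\|_2^2 = \mu\bigl(\{z \mid \Delta_1(\lambda \cdot z) \neq \Delta_1(z)\}\bigr) \; .$$
Take any sequence $\lambda_n \in \Lambda_n$. The unitaries $u_{\lambda_n}$ commute with $\rL(\Gamma \times \Lambda)$ and asymptotically commute with $\rL^\infty(Z)$, so that they form a central sequence in $N$. Let $\zeta_n(g)$ be the $2$-norm of the $g$-th Fourier coefficient of $u_{\lambda_n}$ in $Q \rtimes \Gamma$. Then $\zeta_n \in \ell^2(\Gamma)$ is asymptotically invariant under conjugation. Since $\Gamma$ is not inner amenable, the restriction of $\zeta_n$ to $\Gamma \setminus \{e\}$ tends to $0$ in norm. This means that $\|u_{\lambda_n} - E_Q(u_{\lambda_n})\|_2 \to 0$, and \eqref{eq.central} follows.

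Put $\eps = 1/100$. For $k < l \leq \infty$, let $\beta_{k,l}(z)$ be the list of the coordinates of $\Delta_2(z)$ in the positions $j$ with $k < j \leq l$. The sequences $\Delta_2(s \cdot z)$ and $\Delta_2(z)$ eventually agree for all $s \in \Gamma$. So we can fix $k$ such that
\begin{equation}\label{eq.tail}
\sum_{s \in \{a,b\}} \mu\bigl(\{z \mid \beta_{k,\infty}(s \cdot z) \neq \beta_{k,\infty}(z)\}\bigr) < \eps \; .
\end{equation}
By \eqref{eq.central}, we can then fix $n \geq 2^k$ with $2\eta_n < \eps$.

Let $G_0$ be the set of $z \in Z$ such that $\Delta_1(\lambda \cdot z) = \Delta_1(z)$ for more than half of the $\lambda \in \Lambda_n$. By Markov's inequality, $\mu(Z \setminus G_0) \leq 2\eta_n < \eps$. Two subsets that each contain more than half of an orbit must intersect. Hence $\Delta_1$ is constant on $G_0 \cap \Lambda_n \cdot z$ for every $z$. Since $\Delta$ is injective, $\beta_{k,\infty}$ is at most $2^k$-to-one on each of the finite sets $G_0 \cap \Lambda_n \cdot z$. For finite $l > k$, let $G_l$ be the set of $z \in G_0$ such that $\beta_{k,l}$ is at most $2^k$-to-one on $G_0 \cap \Lambda_n \cdot z$. The sets $G_l$ increase to $G_0$. Fix $l$ such that $G := G_l$ satisfies $\mu(Z \setminus G) < \eps$.

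Let $U_1,\ldots,U_m$ be the partition of $G$ into level sets of $\beta_{k,l}$. Every $U_i$ meets every $\Lambda_n$-orbit in at most $2^k \leq n$ points. If $z \in U_i$ and $s \cdot z \notin U_i$, then either $s \cdot z \notin G$ or $\beta_{k,\infty}(s \cdot z) \neq \beta_{k,\infty}(z)$. Using Lemma \ref{lem.thin} and \eqref{eq.tail}, we get
$$\frac{1-\eps}{4} \leq \frac{1}{4} \sum_{i=1}^m \mu(U_i) \leq 2 \sum_{s \in \{a,b\}} \sum_{i=1}^m \mu(U_i \setminus s^{-1} U_i) \leq 4 \, \mu(Z \setminus G) + 2\eps \leq 6\eps \; .$$
This is absurd for $\eps = 1/100$, so that $\Delta$ cannot exist.

Finally, under the isomorphism of Lemma \ref{lem.iso}, the algebras $\rL^\infty(Z)$ and $\rL^\infty(X) \ovt D$, with $D \subset R$ the diagonal subalgebra, are Cartan subalgebras of the same factor. Their equivalence relations are not isomorphic, so they are not conjugate by an automorphism.
\end{proof}

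\begin{remark}
Theorem \ref{thm.main} and Remark \ref{rem.necessary} show that, for a free ergodic p.m.p.\ action of a relatively strongly solid group, all Cartan subalgebras of $(\rL^\infty(X) \rtimes \Gamma) \ovt R$ split up to unitary conjugacy iff the action is strongly ergodic. We do not know a necessary and sufficient condition for uniqueness up to an automorphism. Nor do we know whether an infinite tensor product of factors $M$ as in Theorem \ref{thm.main} has a unique Cartan subalgebra up to an automorphism. The proof of Lemma \ref{lem.tail} uses that only a finite dimensional tensor factor is discarded.
\end{remark}

\end{document}
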